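\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Holomorphic embeddings of a compact ball quotient that are not totally geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a holomorphic embedding of a compact quotient of $\B^2$ into a finite volume quotient of $\B^5$ that is not totally geodesic. Thus the rigidity theorem of Cao and Mok fails in higher codimension even for embeddings, and Siu's embedding problem has a negative answer if the target is allowed to have cusps. We also obtain non-isometric embeddings into quotients of Type IV domains.
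\end{abstract}

\section{Introduction}

Holomorphic maps defined on the unit ball $\B^n\subset\C^n$, $n\geq 2$, tend to be rigid when the codimension is small. By the work of Webster \cite{W}, Faran \cite{Fa} and Huang \cite{Hu}, a proper map from $\B^n$ to $\B^N$ with $N<2n-1$ is totally geodesic if it is $C^2$ up to the boundary. Xiao and Yuan \cite{XY} proved that an algebraic proper map from $\B^n$ to the Type IV domain $D^{IV}_m$ is an isometry for $n\geq 4$ and $n+1\leq m\leq 2n-3$. Both statements fail in higher codimension, because of the Whitney map. For maps between balls, the boundary regularity cannot simply be dropped either \cite{Do}.

A natural substitute for boundary regularity is equivariance under a cocompact lattice. It has long been asked whether this forces rigidity in every codimension. By a complex hyperbolic space form we mean a quotient of a ball by a torsion-free discrete group of automorphisms. In 1984 Siu \cite{Si} asked whether every holomorphic embedding $f:X\to Y$ between compact complex hyperbolic space forms with $\dim X\geq 2$ is totally geodesic. The relation of this problem to proper maps between balls is discussed by D'Angelo and Xiao \cite{DX}. The main positive result is due to Cao and Mok \cite{CM}: if $X$ is compact of dimension $n$ and $Y$ is any complex hyperbolic space form of dimension at most $2n-1$, then every holomorphic immersion $X\to Y$ is totally geodesic. To \cite{To} extended this to proper immersions between space forms of finite volume. In higher codimension, total geodesy is known when the tangent sequence splits (Mok \cite{M}), and for a surface in a fourfold when the normal bundle splits (Du \cite{Du}). To our knowledge no example of a non-totally geodesic immersion with compact source has appeared in the literature (cf. \cite{KM}, \cite{Du}).

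We show that the theorem of Cao and Mok does not hold without a bound on the codimension, even if $f$ is assumed to be injective. Write $\equiv$ for numerical equivalence.

\begin{theorem}\label{main}
There exist a compact complex hyperbolic space form $X$ of dimension $2$, a complex hyperbolic space form $Y$ of dimension $5$ and of finite volume, and a holomorphic embedding $f:X\to Y$ that is not totally geodesic. More precisely,
\begin{equation}\label{ratio}
f^*K_Y\equiv \tfrac12 K_X,
\end{equation}
whereas a totally geodesic embedding satisfies $f^*K_Y\equiv 2K_X$.
\end{theorem}

We make some remarks on the scope of this result.

\begin{remark}
\begin{enumerate}
\item The manifold $Y$ has cusps. So Theorem \ref{main} answers Siu's question in the generality in which Cao and Mok treated it, with $X$ compact and $Y$ arbitrary. It does not settle the case of an embedding with both $X$ and $Y$ compact.
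\item By \cite{CM} there is no such example with $\dim Y\leq 3$. We do not decide whether there is an embedded example with $\dim Y=4$, or one with $\dim X\geq 3$.
\item The embedding $f$ lifts to a holomorphic map $\B^2\to\B^5$ that is equivariant under a cocompact lattice and is a covering onto a closed, non-linear complex submanifold of $\B^5$. We do not claim that this lift is proper. In particular the conjecture on convex cocompact representations stated in \cite{GWZ} is not affected.
\end{enumerate}
\end{remark}

The example also gives embeddings into higher dimensional targets and into quotients of Type IV domains. All domains carry their Bergman metrics.

\begin{corollary}\label{cor}
There is a compact complex hyperbolic space form $X$ of dimension $2$ with the following properties.
\begin{enumerate}
\item For every $N\geq 5$, $X$ has a holomorphic embedding into a complex hyperbolic space form of dimension $N$ that is not totally geodesic.
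\item For every $m\geq 10$, $X$ has a holomorphic embedding into a quotient of $D^{IV}_m$ by a torsion-free discrete group that is not an isometry for any normalizing constant.
\end{enumerate}
\end{corollary}

The construction starts from the seven conics that Klein \cite{Kl} attached to the simple group of order $168$. They define a Veronese embedding $\PP^2\to\PP^5$ under which the braid arrangement pulls back to Klein's arrangement of $21$ lines. With branching of order three, the braid arrangement gives one of the ball quotients of Deligne and Mostow \cite{DM}, \cite{Mo}. Klein's arrangement gives a compact ball quotient too. This is known (cf. \cite{BHH}, \cite{CHL}, \cite{De2}), and we recover it by Hirzebruch's method of computing Chern numbers. In Section 3 we show that the Veronese embedding induces an immersion between these two orbifolds. Maps between ball quotients have been obtained from maps of moduli spaces before, by Deraux \cite{De1} and by Deroin and March\'e \cite{DeM}. The latter solved Siu's companion problem on surjective maps in this way.

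The harder point is injectivity. The preimage of the surface in $\B^5$ has $3$, $24$ or $27$ branches at the points lying over the $21$ lines. These branches have to be placed on different irreducible components in a single finite cover. In Section 4 we find a maximal isotropic subspace of the Burau representation over $\F_4$ that is invariant under the monodromy of the surface. Its stabilizer turns out to separate all the branches.

\section{Preliminaries and Klein's Conics}

Throughout, $\eps$ is a primitive cube root of unity in $\C$ or in $\F_4$, and $\Br_k$ is the braid group with standard generators $\sigma_1,\dots,\sigma_{k-1}$. Put
$$E_k=\{w\in\C^k: w_1+\cdots+w_k=0\}.$$
Let $Q$ be the complement in $\PP(E_7)=\PP^5$ of the seven points at which six coordinates are equal. Put $\Sigma=S_7$ and $\cY=Q/\Sigma$, and let $\Delta\subset\cY$ be the image of the $21$ hyperplanes $w_i=w_j$. An element of $\Sigma$ that fixes a hypersurface of $Q$ pointwise has an eigenvalue of multiplicity $5$ on $E_7$, so it is a transposition or the identity. Let $\cY^\circ$ be the image of the set where $\Sigma$ acts freely. The cone over $\cY^\circ$ in $E_7/\Sigma$ differs from the space of configurations of seven distinct points with sum zero by a subset of codimension at least two. Hence its fundamental group is $\Br_7$.

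The following is the theorem of Deligne and Mostow \cite{DM}, in the half-integral form of Mostow \cite{Mo}, for the weights $\frac16(1,1,1,1,1,1,1,5)$ with the last point at infinity. See also \cite{Th}, \cite{CHL}, and \cite{Mc} for the identification of the monodromy.

\begin{theorem}[Deligne--Mostow]\label{DMthm}
There are a lattice $\Lambda\subset\Aut(\B^5)$ and a holomorphic map $\pi:\B^5\to\cY$ inducing an isomorphism $\B^5/\Lambda\cong\cY$. The map $\pi$ has ramification index $3$ over $\Delta$ and has no other branch divisor. It is an unramified covering over $\cY^\circ$. The resulting surjection $\beta:\Br_7\to\Lambda$ is the projectivized reduced Burau representation at a primitive sixth root of unity. In particular, the kernel of $\beta$ acts by scalars in the representation on $\mathbb{Z}[\eps]^6$ given by
\begin{equation}\label{burau}
\sigma_je_j=\eps e_j,\quad \sigma_je_{j+1}=e_{j+1}+e_j,\quad \sigma_{j+1}e_j=e_j-\eps e_{j+1},
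\end{equation}
and $\sigma_je_l=e_l$ for $|j-l|\geq 2$.
\end{theorem}

The local models for $\pi$ come from the Shephard groups generated by reflections of order three. We recall what we need from Coxeter \cite{Co} and Orlik--Solomon \cite{OS}. Put $a_k=6/(6-k)$.

\begin{theorem}\label{shep}
\begin{itemize}
\item[(i)] For $k=2,3,4$, the quotient $R_k$ of $\Br_k$ by the relation $\sigma_1^3=1$ is a finite reflection group in $\C^{k-1}$, of order $3$, $24$, $648$ respectively, and $R_3\cong SL_2(\F_3)$. Its quotient map can be written as $\psi_k:\C^{k-1}\to E_k/S_k$, with ramification index $3$ over the discriminant and no other branching.
\item[(ii)] For $k=3,4$, let $D_k$ be the dihedral reflection group of order $2k$. There is a finite quotient map $\chi_k:\C^2\to\C^2/D_k$, of degree $24$, $72$ respectively, with ramification index $3$ over the discriminant and no other branching.
\end{itemize}
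Under $\psi_k$ and $\chi_k$, a homogeneous invariant of degree $j$ pulls back to a homogeneous polynomial of degree $ja_k$.
\end{theorem}

Write $A\asymp B$ if $A/B$ lies between two positive constants. By homogeneity,
\begin{equation}\label{homog}
|w|\asymp|\eta|^{a_k}\quad\text{if $w$ is a vector representing $\psi_k(\eta)$ or $\chi_k(\eta)$.}
\end{equation}

\begin{lemma}\label{unique}
Let $h_1,h_2:(\C^N,0)\to(Z,z)$ be finite surjective germs onto a normal germ. Assume that for every prime divisor $P$ of $Z$ there is an integer $e(P)$ such that $h_1$ and $h_2$ have ramification index $e(P)$ along all divisors over $P$. Then $h_1$ and $h_2$ differ by an automorphism of $(\C^N,0)$.
\end{lemma}

\begin{proof}
Let $T$ be the normalization of an $N$-dimensional irreducible component of the fiber product. Over a general point of $P$ the fiber product has the equation $x^{e(P)}=y^{e(P)}$. So both projections $T\to(\C^N,0)$ are unramified in codimension one. By purity of the branch locus they are isomorphisms.
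\end{proof}

Let $q=[w]\in Q$. A {\em cluster} of $q$ is a maximal set of at least two indices on which $w_j$ is constant. Let $W_q$ be the product of the symmetric groups of the clusters. This is the stabilizer of the vector $w$, and it is contained in the stabilizer $\Sigma_q$ of the point $q$. Assume that the clusters have sizes $k_1,\dots,k_l\leq 4$. Near $q$ we identify $Q$, equivariantly for $W_q$, with $\C^r\times\prod E_{k_j}$, where $W_q$ acts trivially on $\C^r$. The map $Q/W_q\to\cY$ has local degree $[\Sigma_q:W_q]$ at $q$ and is unramified in codimension one there. By Lemma \ref{unique}, the germ of $\pi$ at any point $y$ over $q$ is isomorphic to
\begin{equation}\label{chartY}
\C^r\times\prod\C^{k_j-1}\xrightarrow{\ \mathrm{id}\times\prod\psi_{k_j}\ }\C^r\times\prod E_{k_j}/S_{k_j}\longrightarrow\cY .
\end{equation}
The deck group of the first arrow is a subgroup of the stabilizer $\Lambda_y$. We denote it by $R_y$. Thus
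\begin{equation}\label{Ry}
R_y\cong\prod R_{k_j},\qquad [\Lambda_y:R_y]=[\Sigma_q:W_q].
\end{equation}

\medskip

Next let $G\subset SL_3(\C)$ be Klein's simple group of order $168$. We use the following classical facts (cf. \cite{Kl}, \cite{El}).

\begin{itemize}
\item[(K1)] $G$ has $21$ involutions. Each acts as $-1$ on a plane of $\C^3$, so it fixes pointwise a line of $\PP^2$, called its {\em mirror}. No other non-trivial element fixes a curve pointwise. The mirrors meet in $28$ triple points and $21$ quadruple points and nowhere else, and each mirror contains four points of each kind. The stabilizer of a $k$-fold point is the dihedral group $D_k$ generated by the $k$ corresponding involutions. So the points of each kind form one orbit.
\item[(K2)] $\pm G$ is a reflection group whose basic invariants have degrees $4$, $6$, $14$.
\item[(K3)] Let $\zeta=e^{2\pi\sqrt{-1}/7}$ and $\alpha=(-1+\sqrt{-7})/2$. In suitable coordinates $G$ permutes the seven quadratic forms
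$$c_j=\zeta^{j}z_1^2+\zeta^{2j}z_2^2+\zeta^{4j}z_3^2+\alpha\left(\zeta^{-j}z_3z_1+\zeta^{-2j}z_1z_2+\zeta^{-4j}z_2z_3\right),$$
$j\in\mathbb{Z}/7$. It acts on the indices as the automorphism group of a Fano plane whose lines are the translates of one of the sets $\pm\{1,2,4\}$. Its elements have order $1$, $2$, $3$, $4$ or $7$. Those of order $2$, $3$, $4$ have non-trivial cycles of lengths $(2,2)$, $(3,3)$, $(4,2)$ respectively.
\end{itemize}

We regard $G$ as a subgroup of $\Sigma$. The forms $c_j$ have sum zero and span the space of all quadratic forms. Hence $c=(c_j):\C^3\to E_7$ induces a $G$-equivariant Veronese embedding $F:\PP^2\to\PP(E_7)$. For $p\in\PP^2$ let $k(p)\in\{0,1,3,4\}$ be the number of mirrors through $p$. Let $W_p$ be the subgroup of the stabilizer $G_p$ generated by the corresponding involutions.

\begin{lemma}\label{clusters}
The difference $c_i-c_j$ is a product of equations of two distinct mirrors, namely those of the involutions exchanging $i$ and $j$. Let $k=k(p)$ and $q=F(p)$. Then $W_p\subset W_q$, and the clusters of $q$ have the following sizes.
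$$\begin{array}{c|cccc}
k&0&1&3&4\\ \hline
\text{clusters}&\text{none}&2,2&3,3&4,2
\end{array}$$
In particular $F(\PP^2)\subset Q$. If $k=3$ or $4$, then $W_p$ acts on a cluster of size $k$ as on the vertices of a regular $k$-gon, and the component of $F$ in the corresponding factor $E_k$ has injective differential at $p$.
\end{lemma}

\begin{proof}
The $21$ involutions contain $42$ transpositions, and $G$ is transitive on the $21$ pairs of indices. So each pair $\{i,j\}$ is exchanged by exactly two involutions. If $g$ is one of them and $gz=-z$, then $c(z)=c(gz)=g\,c(z)$, whence $c_i(z)=c_j(z)$. This gives the factorization. It follows that the clusters of $q$ are the non-trivial orbits of $W_p$. Their sizes and the action on them are read off from the cycle types in (K3).

Two vertices of a regular $k$-gon are exchanged by exactly one reflection. So for $i,j$ in a cluster of size $k$, exactly one of the two factors of $c_i-c_j$ vanishes at $p$. All $k$ mirrors through $p$ occur in this way. Hence the differentials of these differences span the cotangent space at $p$.
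\end{proof}

The next proposition says that the Veronese surface meets its translates under $\Sigma$ only for the obvious reasons. Its proof is elementary and is given in the Appendix.

\begin{proposition}\label{double}
If $\sigma\in\Sigma$ and $\sigma F(p)\in F(\PP^2)$, then $\sigma\in G\,W_{F(p)}$.
\end{proposition}

Put $\cX=\PP^2/G$, and let $\Phi:\cX\to\cY$ be induced by $F$. Since $F$ is injective, Proposition \ref{double} has two consequences. First, {\em $\Phi$ is injective}. Second, for $q=F(p)$ we have
\begin{equation}\label{index}
\Sigma_q=G_pW_q,\qquad\text{and hence}\qquad [\Sigma_q:W_q]\leq[G_p:W_p].
\end{equation}
In particular $\cX^\circ=\Phi^{-1}(\cY^\circ)$ is the image of the set where $G$ acts freely.

\section{On immersions into quotients of $\B^5$}

For $p\in\PP^2$ choose local coordinates $(x_1,x_2)$ centered at $p$ in which $W_p$ acts linearly. We define a finite germ $(\C^2,0)\to(\PP^2/W_p,p)$ as follows. If $k(p)=0$ it is the identity. If $k(p)=1$, let $x_1=0$ be the mirror and let $W_p$ fix $x_2$; the germ is given by $x_1^2=\xi_1^3$, $x_2=\xi_2$. If $k=k(p)\geq3$ it is $\chi_k$. The degree $d_p$ of this germ is given by
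\begin{equation}\label{dp}
\begin{array}{c|cccc}
k(p)&0&1&3&4\\ \hline
|W_p|&1&2&6&8\\
d_p&1&3&24&72
\end{array}
\end{equation}
Let $\varphi_p$ be its composition with $\PP^2/W_p\to\cX$. Then $\varphi_p$ has degree $d_p[G_p:W_p]$. It has ramification index $3$ over the image $M\subset\cX$ of the mirrors, and no other branch divisor.

\begin{lemma}\label{lift}
For every $p$ there is a germ of holomorphic immersion $g_p:(\C^2,0)\to\B^5$ with $\pi\circ g_p=\Phi\circ\varphi_p$.
\end{lemma}

\begin{proof}
Put $k=k(p)$ and $q=F(p)$, and use the chart (\ref{chartY}). If $k=0$, take $g_p=F$.

Let $k=1$. Then $Q$ has local coordinates $(v,\delta_1,\delta_2)$, where $v\in\C^3$ and $\delta_1,\delta_2$ are the differences within the two clusters. The chart is given by $\delta_j^2=\eta_j^3$. By equivariance, $v\circ F$ is even in $x_1$. By Lemma \ref{clusters}, $\delta_j\circ F=x_1u_j$, where $u_j$ is a unit that is even in $x_1$. So $v\circ F$ and $u_j$ are holomorphic functions of $\xi$, and we may take
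$$g_p=\left(v\circ F,\ \xi_1u_1^{2/3},\ \xi_1u_2^{2/3}\right).$$
The restriction of $F$ to the mirror is an immersion, so $\partial(v\circ F)/\partial\xi_2\neq0$ at the origin. Hence $g_p$ is an immersion.

Let $k=3$ or $4$. Here $G_p=W_p$, so $\Sigma_q=W_q$ by (\ref{index}). By the previous cases and Lemma \ref{unique}, $\Phi\circ\varphi_p$ lifts to $\B^5$ near every point of a small punctured ball $U\subset\C^2$. The image of any open set meets $\cY^\circ$, so two local lifts differ by a unique element of $\Lambda$. The germs of lifts therefore form a covering space of $U$. As $U$ is simply connected, there is a lift $g_p$ on all of $U$. As $U$ is connected, $g_p$ takes values in the chart (\ref{chartY}) at a single point over $q$, and it extends holomorphically to the origin.

Fix a cluster of size $k$. Let $\eta$ be the corresponding component of $g_p$ in $\C^{k-1}$, and $w$ the component of $F$ in $E_k$. Let $x$ represent $\chi_k(\xi)$. By (\ref{homog}) and Lemma \ref{clusters},
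$$|\eta(\xi)|^{a_k}\asymp|w(x)|\asymp|x|\asymp|\xi|^{a_k}.$$
Thus $|\eta(\xi)|\asymp|\xi|$, and $d\eta(0)$ is injective.
\end{proof}

Consider the reduced fiber product $\cX\times_{\cY}\B^5$. Near a point $([p],y)$ with $y=g_p(0)$, it is the union of the images of the maps $(\varphi_p,\lambda g_p)$, $\lambda\in\Lambda_y$. By Lemma \ref{lift} each of these images is a smooth surface. Hence the normalization of the fiber product is smooth, and $\Lambda$ acts transitively on its fibers over $\cX$. Let $\widetilde X$ be a connected component of the normalization, and let $H\subset\Lambda$ be its stabilizer. We obtain the following.
\begin{itemize}
\item The projection $\tilde f:\widetilde X\to\B^5$ is an $H$-equivariant holomorphic immersion.
\item $\widetilde X/H=\cX$, and the germ of $\widetilde X\to\cX$ at a point $\xi$ over $[p]$ is isomorphic to $\varphi_p$. In particular
\begin{equation}\label{Hxi}
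|H_\xi|=d_p\,[G_p:W_p].
\end{equation}
\item For a suitable base point, $H$ is the image of $\pi_1(\cX^\circ)\to\pi_1(\cY^\circ)\to\Lambda$.
\end{itemize}

For a torsion-free subgroup $\Lambda'\subset\Lambda$ of finite index put
$$X=\widetilde X/(H\cap\Lambda'),\qquad Y=\B^5/\Lambda'.$$
Then $X$ is a connected compact complex surface, and $\tilde f$ induces an immersion $f:X\to Y$.

\begin{proposition}\label{ball}
$X$ is a compact complex hyperbolic space form, and $(\ref{ratio})$ holds.
\end{proposition}

\begin{proof}
The map $\nu:X\to\cX$ is finite, say of degree $d$, and it is locally isomorphic to the maps $\varphi_p$. Let $\ell$ be the rational divisor class on $\cX$ that pulls back to the class of a line in $\PP^2$. Then $\ell^2=1/168$. The map $\PP^2\to\cX$ has ramification index $2$ over $M$, so $M\equiv42\ell$ and $K_\cX+\frac12M\equiv-3\ell$. Therefore
$$K_X\equiv\nu^*\left(K_\cX+\tfrac23M\right)\equiv4\,\nu^*\ell .$$
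So $K_X$ is ample and $c_1^2(X)=16\cdot d/168$.

Let $P_k=\{p\in\PP^2:k(p)=k\}$. By (K1) the Euler characteristics of these sets are
$$e(P_4)=21,\quad e(P_3)=28,\quad e(P_1)=21(2-8)=-126,\quad e(P_0)=80.$$
Over $[p]\in\cX$ there are $168/|G_p|$ points of $\PP^2$ and $d|W_p|/(d_p|G_p|)$ points of $X$. The ratio of the second number to the first is $\frac{d}{168}\cdot\frac{|W_p|}{d_p}$. Additivity of the Euler characteristic and (\ref{dp}) now give
$$c_2(X)=\frac{d}{168}\left(80-126\cdot\frac23+28\cdot\frac{6}{24}+21\cdot\frac{8}{72}\right)=\frac{16}{3}\cdot\frac{d}{168}.$$
Thus $c_1^2(X)=3c_2(X)$. By Yau's theorem \cite{Ya}, the universal cover of $X$ is $\B^2$.

Finally, $K_Y$ is the pull-back of $K_\cY+\frac23\Delta$. On $Q$ this class pulls back to $K_Q$ plus one third of the $21$ hyperplanes, that is, to $\mathcal O(-6+7)=\mathcal O(1)$. Since $F^*\mathcal O(1)=\mathcal O(2)$, we get $f^*K_Y\equiv2\,\nu^*\ell\equiv\frac12K_X$.
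\end{proof}

\section{On the injectivity of the immersion}

It remains to choose $\Lambda'$ so that $f$ is injective. We will find a subgroup $\Lambda_0\subset\Lambda$ of finite index that contains $H$ and has the same stabilizers as $H$ along $\widetilde X$.

\subsection{The Burau representation modulo $2$}

Reduce (\ref{burau}) modulo $2$ and replace $e_j$ by $\eps^{-j}e_j$. This gives a representation of $\Br_7$ on $V=\F_4^6$ with the following description. Define a Hermitian form on $V$ by $(e_i,e_j)=1$ for $|i-j|\leq1$ and $(e_i,e_j)=0$ otherwise. It is non-degenerate. Call $e\in V$ a {\em root} if $(e,e)=1$, or equivalently if $e$ is not isotropic. For a root $e$ put
$$r_e(x)=x+\eps^2(x,e)\,e.$$
This is a unitary reflection with $r_e(e)=\eps e$, and it depends only on the line spanned by $e$. The generator $\sigma_j$ acts as $r_{e_j}$. By Theorem \ref{DMthm}, the action of $\Br_7$ on the finite set of subspaces of $V$ factors through $\Lambda$.

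An embedded arc in $\C$ that joins two of the seven points and avoids the others determines a half twist. This is conjugate to $\sigma_1$, so it acts as the reflection in a root. Two disjoint arcs give a pair of half twists conjugate to $(\sigma_1,\sigma_3)$, so their roots are orthogonal. Two arcs that meet only in one endpoint give a pair conjugate to $(\sigma_1,\sigma_2)$, so their roots are not orthogonal. If six arcs form an embedded tree on the seven points, then their half twists generate $\Br_7$ (cf. \cite{Se}). Hence their roots form a basis of $V$.

\subsection{An invariant isotropic subspace}

Let $\mathcal C$ be the quotient by $\pm G$ of the complement in $\C^3$ of the $21$ mirror planes. The map $c$ induces $\pi_1(\mathcal C)\to\Br_7$. Denote its image by $\mathcal H$. After removing finitely many curves, $\mathcal C$ is a $\C^*$-bundle over $\cX^\circ$. Hence
$$H=\beta(\mathcal H).$$

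\begin{lemma}\label{gens}
For a suitable base point near a triple point, $\mathcal H$ is generated by three braids $s,t,u$ with the following properties. Each is the product of the half twists along two disjoint arcs, and the six arcs form an embedded tree. The seven points can be numbered so that the arcs of $s$ are $12$, $45$ and those of $u$ are $23$, $56$. Here $\{1,2,3\}$ and $\{4,5,6\}$ are the clusters of the triple point, and these four arcs lie in small discs around the clusters. Up to the evident symmetries, the arcs of $t$ are
$$\mathrm{(a)}\ \ 72,\ 16;\qquad\text{or}\qquad\mathrm{(b)}\ \ 71,\ 26;\qquad\text{or}\qquad\mathrm{(c)}\ \ 71,\ 35.$$
\end{lemma}

\begin{proof}
Let $a,b$ be the basic invariants of degrees $4$ and $6$, and put $\tau=\prod c_j$. By (K2),
$$\prod_j\left(x-c_j(z)\right)=P_{a,b}(x)-\tau,$$
where $P_{a,b}$ is monic of degree $7$ and its coefficients are polynomials in $a,b$. Since $c$ vanishes only at the origin, $\tau$ is not a polynomial in $a,b$. So $(a,b,\tau)$ are coordinates on $\C^3/\pm G$. By Lemma \ref{clusters}, $\mathcal C$ is the set where $\tau$ is not a critical value of $P_{a,b}$. Its complement is the zero set of a polynomial that is monic in $\tau$. By the theorem of Zariski and van Kampen, for generic $(a,b)$ the group $\pi_1(\mathcal C)$ is generated by loops in the $\tau$-line over $(a,b)$.

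A generic $\tau$-line misses the two curves that come from the triple and quadruple points. So over each critical value $P_{a,b}$ has exactly two critical points, both simple, and there are three critical values. Join a base point to them by three simple paths that are otherwise disjoint. The preimage of each path under $P_{a,b}$ contains two disjoint arcs through the critical points. The loop around the path gives the product of the half twists along these two arcs. Call the three braids $s,t,u$. The six arcs meet only at endpoints. They form a connected graph because the monodromy of $P_{a,b}$ is transitive. So they form a tree.

Take $(a,b)$ close to $(a_0,b_0)$, where $(a_0,b_0,\tau_0)$ lies over a triple point. The roots of $P_{a_0,b_0}-\tau_0$ have multiplicities $3,3,1$. Hence exactly two critical values of $P_{a,b}$ lie in a small disc around $\tau_0$. Choose the base point and the paths for $s$ and $u$ in this disc. The preimage of the disc consists of three discs, of degrees $3,3,1$. Each of the first two contains one arc of $s$ and one arc of $u$. This gives the stated numbering.

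Now take any two of the three braids. Their four arcs form disjoint alternating paths on at most seven vertices, so the lengths of these paths are $(4)$, $(3,1)$, $(2,2)$ or $(2,1,1)$. The product of the two permutations then has order $5$, $4$, $3$ or $6$ respectively. This product lies in $G$, so only $(3,1)$ and $(2,2)$ occur. In both cases the arcs of the two braids have exactly two endpoints in common.

Since the graph is a tree, one arc of $t$ joins $7$ to a cluster, which we may take to be $\{1,2,3\}$. The other arc joins the two clusters. Among the three endpoints other than $7$, exactly two lie in $\{1,2,4,5\}$ and exactly two lie in $\{2,3,5,6\}$. So one lies in each of $\{1,4\}$, $\{2,5\}$, $\{3,6\}$. Up to exchanging $s$ and $u$, this leaves (a), (b) and (c).
\end{proof}

Let $V_1\subset V$ be the span of the roots of the arcs $12$ and $23$.

\begin{proposition}\label{lagr}
There is an $\mathcal H$-invariant subspace $I\subset V$ with $I=I^\perp$ and $I\cap V_1=0$.
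\end{proposition}

\begin{proof}
For $g\in\{s,t,u\}$ let $U_g$ be the plane spanned by the two orthonormal roots of $g$, and let $\pr_g$ be the orthogonal projection onto $U_g$. Then $V=U_s\oplus U_t\oplus U_u$, and $g$ acts as $1+\eps^2\pr_g$. Every non-zero element of $\F_4$ has norm $1$. So a non-zero vector of $U_g$ is isotropic exactly when both of its coordinates are non-zero. We look for isotropic lines $I_g\subset U_g$ such that
\begin{equation}\label{compat}
\pr_h(I_g)\subset I_h\quad\text{and}\quad\pr_g(I_h)\subset I_g\qquad\text{for all } g\neq h.
\end{equation}
The maps $\pr_h|_{U_g}$ and $\pr_g|_{U_h}$ are adjoint to each other.

Suppose that the arcs of $g$ and $h$ form paths of lengths $(2,2)$. Then $\pr_h|_{U_g}$ has a monomial matrix, so it is an isometry with inverse $\pr_g|_{U_h}$. In this case (\ref{compat}) just says that $I_h=\pr_h(I_g)$.

Suppose that they form paths of lengths $(3,1)$, and that the middle arc of the long path belongs to $g$. This arc meets both arcs of $h$, while the other arc of $g$ meets neither. So $\pr_h(U_g)$ is an isotropic line $J$, and the kernel of $\pr_g|_{U_h}$ is $J^\perp\cap U_h=J$. In this case (\ref{compat}) holds if $I_h=J$, whatever $I_g$ is. We say that the pair {\em prescribes} $I_h$.

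The pair $(s,u)$ always has type $(2,2)$. The other two pairs are as follows.
$$\begin{array}{c|cc}
&(s,t)&(t,u)\\ \hline
\mathrm{(a)}&\text{prescribes }I_t&\text{type }(2,2)\\
\mathrm{(b)}&\text{prescribes }I_t&\text{prescribes }I_u\\
\mathrm{(c)}&\text{type }(2,2)&\text{prescribes }I_u
\end{array}$$
In each case the three conditions determine the three lines without conflict.

Put $I=I_s\oplus I_t\oplus I_u$. By (\ref{compat}) it is invariant under $s,t,u$. For $x\in I_g$ and $x'\in I_h$ we have $(x,x')=(\pr_hx,x')=0$. So $I$ is totally isotropic of dimension $3$, that is, $I=I^\perp$. Finally, write a vector of $I$ in the basis of the six roots. If its coordinates along the arcs $45$ and $56$ vanish, then so do its coordinates along $12$ and $23$. Thus $I\cap V_1=0$.
\end{proof}

Let $\Lambda_0\subset\Lambda$ be the stabilizer of $I$. It has finite index in $\Lambda$ and contains $H$.

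\subsection{Proof of Theorem \ref{main}}

The main step is the following estimate.

\begin{proposition}\label{key}
Let $\xi\in\widetilde X$ lie over $[p]$, and let $y=\tilde f(\xi)$. Then $|R_y\cap\Lambda_0|\leq d_p$.
\end{proposition}

\begin{proof}
The group $H\subset\Lambda_0$ is transitive on the points over $[p]$, so it suffices to treat one of them. Follow a path in $\mathcal C$ from the base point to a point lying near $p$. At its end, each cluster of $F(p)$ lies in a small disc. The braids supported in these discs form a subgroup $\mathcal B\cong\prod\Br_{k_j}$ of $\Br_7$. The lift of the path determines a point $\xi$, for which $\beta$ restricts to the natural surjection $\mathcal B\to R_y\cong\prod R_{k_j}$. A small loop around a mirror through $p$ gives an element of $\mathcal H\cap\mathcal B$. This element is the product of the half twists along two disjoint arcs in the discs, which join the two pairs exchanged by the involution.

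We make two observations, using that $I=I^\perp$ contains no root.
\begin{itemize}
\item[(A)] No reflection $r_e$ preserves $I$. Otherwise $(r_e-1)I\subset I\cap\langle e\rangle=0$, and so $e\in I^\perp$.
\item[(B)] If $e,e'$ are orthogonal roots and $r_er_{e'}$ preserves $I$, then $I\cap\langle e,e'\rangle\neq0$. Otherwise $(r_er_{e'}-1)I=0$, and again $e\in I^\perp$.
\end{itemize}
Put $K=R_y\cap\Lambda_0$. If $k(p)=0$ there is nothing to prove.

\medskip

{\bf Case I:} $k(p)=1$. Here $|R_y|=9$. By (A), $K\neq R_y$. So $|K|\leq3$.

\medskip

{\bf Case II:} $k(p)=3$. All triple points are equivalent, so we may use the one in Lemma \ref{gens}. Then $R_y=R_3\times R_3$, where the first factor is generated by the half twists $h_1,h_2$ along $12$ and $23$. The group $K$ contains $\beta(s)$ and $\beta(u)$, so it projects onto the first factor. Hence $K\cap(R_3\times1)$ is normal in $R_3\cong SL_2(\F_3)$.

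Suppose that this intersection is not trivial. Then it contains the central element of order two, which is the image of $\gamma=(h_1h_2)^3$. So $\gamma$ preserves $I$. Since $(\gamma-1)V\subset V_1$ and $I\cap V_1=0$, it fixes $I$ pointwise. As $\gamma$ is unitary, we get
$$(\gamma-1)V\subset I^\perp\cap V_1=0.$$
But $\gamma$ is conjugate to $(\sigma_1\sigma_2)^3$, and a direct computation gives $(\sigma_1\sigma_2)^3e_3=e_1+e_2+e_3$. This is a contradiction. Hence $K$ injects into the second factor, and $|K|\leq24$.

\medskip

{\bf Case III:} $k(p)=4$. Here $|R_y|=648\cdot3=72\cdot27$. It suffices to show that the $\mathcal B$-orbit of $I$ has at least $27$ elements. Conjugate $\mathcal B$, $\mathcal H$ and $I$ by one braid so that $\mathcal B=\langle\sigma_1,\sigma_2,\sigma_3\rangle\times\langle\sigma_5\rangle$. Put
$$V'=\langle e_1,e_2,e_3\rangle,\qquad V''=V'\oplus\langle e_5\rangle,\qquad e'=e_1+e_2+e_3.$$
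Then $e_1,e_3,e',e_5$ is an orthonormal basis of the $\mathcal B$-invariant space $V''$. We will show that the orbit of $J=I\cap V''$ has at least $27$ elements.

Two of the four reflections in $W_p$ act as double transpositions on the cluster of size $4$. The other two act as a transposition on each cluster. Apply (B) to a loop around a mirror of each kind. The first kind shows that $J\cap V'\neq0$. The second kind shows that $J$ contains a vector $v+e_5$, where $v\in V'$ is a root. So $J$ is a totally isotropic plane.

In the basis $e_1,e_3,e'$, the roots of $V'$ are the vectors with one or three non-zero coordinates. They span the three coordinate axes and nine further lines. The group $\langle\sigma_1,\sigma_3\rangle$ is transitive on the nine lines. Since $e_2=e_1+e_3+e'$, the reflection $\sigma_2$ sends each axis to one of the nine. Hence $\langle\sigma_1,\sigma_2,\sigma_3\rangle$ is transitive on all twelve lines. In particular the image of $\mathcal B$ contains $r_{e'}$, so it induces all invertible diagonal transformations of $V''$.

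Let $v_1,v_2,v_3$ be the vectors $e_1,e_3,e'$ in any order. Move $v$ to a multiple of $v_1$ by an element of $\langle\sigma_1,\sigma_2,\sigma_3\rangle$. The image of $J$ meets $V'$ in an isotropic line orthogonal to $v_1$. So it has the form
$$\langle\,\kappa v_1+e_5,\ v_2+\kappa'v_3\,\rangle,\qquad\kappa,\kappa'\in\F_4^*.$$
The diagonal transformations produce all nine values of $(\kappa,\kappa')$. The three choices of $v_1$ then give $27$ distinct planes in the orbit of $J$. Hence $|K|\leq72$.
\end{proof}

\medskip

{\bf Proof of Theorem \ref{main}.} Let $\xi\in\widetilde X$ lie over $[p]$, and put $y=\tilde f(\xi)$, $q=F(p)$. By (\ref{Ry}), (\ref{index}), Proposition \ref{key} and (\ref{Hxi}),
$$|\Lambda_y\cap\Lambda_0|\leq[\Sigma_q:W_q]\cdot|R_y\cap\Lambda_0|\leq[G_p:W_p]\,d_p=|H_\xi|.$$
Since $H_\xi\subset\Lambda_y\cap\Lambda_0$, it follows that
\begin{equation}\label{stab}
\Lambda_y\cap\Lambda_0=H_\xi .
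\end{equation}
Suppose that $\tilde f(\xi')=\lambda\tilde f(\xi)$ for some $\xi'\in\widetilde X$ and $\lambda\in\Lambda_0$. Since $\Phi$ is injective, $\xi'=h\xi$ for some $h\in H$. Then $h^{-1}\lambda\in\Lambda_y\cap\Lambda_0$. By (\ref{stab}), $\lambda\in H$ and $\xi'=\lambda\xi$.

By Selberg's lemma there is a torsion-free subgroup $\Lambda'\subset\Lambda_0$ of finite index. For any such subgroup, the last paragraph shows that the immersion $f:X\to Y$ of Section 3 is injective. As $X$ is compact, $f$ is an embedding. By Proposition \ref{ball}, $X$ is a compact complex hyperbolic space form and (\ref{ratio}) holds.

The Bergman form of $\B^n$ is $\omega_{\B^n}=-(n+1)\sqrt{-1}\,\partial\bar\partial\log(1-|z|^2)$, and on a quotient it represents $2\pi c_1(K)$. If $f$ were totally geodesic, its lift would be a linear embedding up to automorphisms. This would give $f^*\omega_Y=2\omega_X$ and so $f^*K_Y\equiv2K_X$. Since $K_X$ is ample, this contradicts (\ref{ratio}). \qed

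\medskip

{\bf Proof of Corollary \ref{cor}.} Apply Selberg's lemma to the preimage of $\Lambda_0$ in $SU(5,1)$. This lets us take for $\Lambda'$ the isomorphic image of a torsion-free discrete subgroup of $SU(5,1)$. Through the inclusion $SU(5,1)\subset SU(N,1)$, the group $\Lambda'$ acts freely and properly on $\B^N$ and preserves $\B^5$. So $Y$ is a totally geodesic submanifold of $\B^N/\Lambda'$. This proves the first part.

For the second part, recall that
$$D^{IV}_m=\left\{Z\in\C^m:\ Z\overline Z^t<2,\ 1-Z\overline Z^t+\tfrac14|ZZ^t|^2>0\right\}.$$
The standard totally geodesic embedding $z\mapsto\frac1{\sqrt2}(z,\sqrt{-1}\,z,0)$ of $\B^5$ into $D^{IV}_m$ is equivariant for $SU(5,1)\subset SO(10,2)\subset SO(m,2)$. It induces an embedding $Y\to D^{IV}_m/\Lambda'$, and it pulls the Bergman form back to $\frac m6\omega_{\B^5}$. By (\ref{ratio}), the pull-back of the Bergman form to $X$ is cohomologous to $\frac m{12}\omega_X$. On the other hand, Xiao and Yuan \cite[Section 2]{XY} showed that a local holomorphic isometry from $\B^n$ to $D^{IV}_m$ with $n\geq2$ has isometric constant $m/(n+1)$. Here that constant would be $m/3$. So the embedding of $X$ is not an isometry. \qed

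\section*{Appendix}

{\bf Proof of Proposition \ref{double}.} After rescaling we may assume that $\sigma c(z)=c(z')$, where $z\neq0$ represents $p$. It suffices to prove that $c(z')=g\,c(z)$ for some $g\in G$. Indeed, $g^{-1}\sigma$ then fixes the vector $c(z)$ and so lies in $W_{F(p)}$. The validity of this statement for all $z,z'$ depends only on the double coset $G\sigma G$.

We first list the double cosets. The set $\Sigma/G$ is the set of the $30$ structures of Fano plane on the seven indices. Let $\mathcal F$ be the structure preserved by $G$, and let $L$ be one of its lines.
\begin{itemize}
\item Let $\sigma$ exchange two points of $L$. The lines common to $\mathcal F$ and $\sigma\mathcal F$ are the three lines through the third point of $L$. So the $G$-orbit of $\sigma\mathcal F$ has at least $7$ elements.
\item Let $\sigma$ permute the points of $L$ cyclically. Then $L$ is the only common line. The structures $\sigma\mathcal F$ and $\sigma^{-1}\mathcal F$ are distinct, and they are equivalent under the stabilizer of $L$ in $G$. So the orbit has at least $14$ elements.
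\item Let $\sigma(j)=-j$. There is no common line. The stabilizer of $\sigma\mathcal F$ in $G$ contains the translations. It is a proper subgroup, since the orbits of $G$ on triples have sizes $7$ and $28$. So its order is $7$ or $21$, and the orbit has at least $8$ elements.
\end{itemize}
Since $1+7+14+8=30$, we may assume that $\sigma(j)=-j$ for all $j$, or that $\sigma$ fixes the four indices outside $L$.

\medskip

{\bf Case I:} $\sigma(j)=-j$. Comparing the coefficients of the powers of $\zeta^j$ in (K3) gives
$$z_i'^{\,2}=\alpha z_{i-1}z_i,\qquad z_i^2=\alpha z'_{i-1}z'_i\qquad(i\in\mathbb{Z}/3).$$
Multiplying these equations yields $(z_1z_2z_3)^2=\alpha^6(z_1z_2z_3)^2$. As $|\alpha|^2=2$, some $z_i$ vanishes. Then $z_i'=0$, and hence $z_{i+1}=0$. Repeating this gives $z=0$. So this case does not occur.

\medskip

{\bf Case II:} $\sigma$ fixes the indices outside $L$. The stabilizer of $L$ in $G$ is isomorphic to $S_4$. It acts faithfully on $\C^3$ with determinant one, so in suitable linear coordinates $(x_1,x_2,x_3)$ it is the rotation group of the cube. In these coordinates $\pm G$ contains all signed permutation matrices.

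Under this $S_4$, the space of quadratic forms splits into irreducible representations of dimensions $1$, $2$ and $3$. The four forms $c_j$, $j\notin L$, are linearly independent and are permuted in the natural way. So they span the sum of the summands of dimensions $1$ and $3$, which has the basis
$$x_1^2+x_2^2+x_3^2,\qquad x_1x_2,\qquad x_2x_3,\qquad x_3x_1.$$
These four forms therefore take the same values at $z$ and at $z'$. If no coordinate of $z$ vanishes, then $z'=\pm z$. If exactly one vanishes, say $z=(x_1,x_2,0)$, then $z'=\pm(x_1,x_2,0)$ or $z'=\pm(x_2,x_1,0)$. If two vanish, then $z'$ also has a single non-zero coordinate, and it has the same square. In every case $z'=\pm gz$ for some $g\in G$, and so $c(z')=g\,c(z)$. \qed

\begin{thebibliography}{GWZ}

\bibitem[BHH]{BHH} Barthel, G., Hirzebruch, F. and H\"ofer, T.: Geradenkonfigurationen und Algebraische Fl\"achen, Aspects of Mathematics D4, Vieweg, Braunschweig, 1987.

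\bibitem[CM]{CM} Cao, H.-D. and Mok, N.: {\em Holomorphic immersions between compact hyperbolic space forms}, Invent. Math. 100 (1990), 49--61.

\bibitem[CHL]{CHL} Couwenberg, W., Heckman, G. and Looijenga, E.: {\em Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005), 69--161.

\bibitem[Co]{Co} Coxeter, H. S. M.: {\em Factor groups of the braid group}, Proc. Fourth Canadian Math. Congress (Banff, 1957), 95--122.

\bibitem[DX]{DX} D'Angelo, J. P. and Xiao, M.: {\em Symmetries and regularity for holomorphic maps between balls}, arXiv:1711.06539.

\bibitem[DM]{DM} Deligne, P. and Mostow, G. D.: {\em Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[De1]{De1} Deraux, M.: {\em Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata 150 (2011), 377--389.

\bibitem[De2]{De2} Deraux, M.: {\em Non-arithmetic lattices and the Klein quartic}, J. Reine Angew. Math. 754 (2019), 253--279.

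\bibitem[DeM]{DeM} Deroin, B. and March\'e, J.: {\em Toledo invariants of topological quantum field theories}, arXiv:2207.09952.

\bibitem[Do]{Do} Dor, A.: {\em Proper holomorphic maps between balls in one co-dimension}, Ark. Mat. 28 (1990), 49--100.

\bibitem[Du]{Du} Du, R.: {\em Split normal bundles and rigidity of holomorphic immersions from compact ball quotients}, arXiv:2610.24374.

\bibitem[El]{El} Elkies, N.: {\em The Klein quartic in number theory}, in The Eightfold Way, MSRI Publ. 35, Cambridge Univ. Press, 1999, 51--101.

\bibitem[Fa]{Fa} Faran, J.: {\em The linearity of proper holomorphic maps between balls in the low codimension case}, J. Differential Geom. 24 (1986), 15--17.

\bibitem[GWZ]{GWZ} Gevorgyan, E., Wang, H. and Zimmer, A.: {\em A rigidity result for proper holomorphic maps between balls}, arXiv:2305.18590.

\bibitem[Hu]{Hu} Huang, X.: {\em On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions}, J. Differential Geom. 51 (1999), 13--33.

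\bibitem[Kl]{Kl} Klein, F.: {\em Ueber die Transformation siebenter Ordnung der elliptischen Functionen}, Math. Ann. 14 (1879), 428--471.

\bibitem[KM]{KM} Koziarz, V. and Mok, N.: {\em Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations}, Amer. J. Math. 132 (2010), 1347--1363.

\bibitem[Mc]{Mc} McMullen, C. T.: {\em Braid groups and Hodge theory}, Math. Ann. 355 (2013), 893--946.

\bibitem[M]{M} Mok, N.: {\em On holomorphic immersions into K\"ahler manifolds of constant holomorphic sectional curvature}, Sci. China Ser. A 48 (2005), suppl., 123--145.

\bibitem[Mo]{Mo} Mostow, G. D.: {\em Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES 63 (1986), 91--106.

\bibitem[OS]{OS} Orlik, P. and Solomon, L.: {\em Discriminants in the invariant theory of reflection groups}, Nagoya Math. J. 109 (1988), 23--45.

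\bibitem[Se]{Se} Sergiescu, V.: {\em Graphes planaires et pr\'esentations des groupes de tresses}, Math. Z. 214 (1993), 477--490.

\bibitem[Si]{Si} Siu, Y.-T.: {\em Some recent results in complex manifold theory related to vanishing theorems for the semipositive case}, in Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111, Springer, 1985, 169--192.

\bibitem[Th]{Th} Thurston, W. P.: {\em Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998), 511--549.

\bibitem[To]{To} To, W.-K.: {\em Total geodesy of proper holomorphic immersions between complex hyperbolic space forms of finite volume}, Math. Ann. 297 (1993), 59--84.

\bibitem[W]{W} Webster, S. M.: {\em On mapping an $n$-ball into an $(n+1)$-ball in complex space}, Pacific J. Math. 81 (1979), 267--272.

\bibitem[XY]{XY} Xiao, M. and Yuan, Y.: {\em Holomorphic maps from the complex unit ball to Type IV classical domains}, J. Math. Pures Appl. 133 (2020), 139--166; arXiv:1606.04806.

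\bibitem[Ya]{Ya} Yau, S.-T.: {\em Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.

\end{thebibliography}
\end{document}
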